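# Gluing Figure Eight Bubbles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a gluing theorem for pseudoholomorphic quilts whose seams are allowed to collide. It applies to figure eight bubbles and, more generally, to nodal quilts of any combinatorial type and codimension. Without any regularity assumption it gives finite-dimensional local models, and we prove compactness in the same topology. The main tool is a $W^{1,p}$ theory, for some $p>2$, whose constants do not depend on the widths of the patches.

## 1. Introduction

A pseudoholomorphic quilt is a collection of holomorphic curves in different symplectic manifolds, coupled along seams by Lagrangian correspondences. Wehrheim and Woodward [WW1, WW2] introduced quilts to make Floer theory functorial. The basic degeneration in their theory is *strip shrinking*. A patch between two seams $L_{01}$ and $L_{12}$ has width $\delta\to0$, and the limit has one seam, labelled by the geometric composition $L_{01}\circ L_{12}$. If energy concentrates at scale $\delta$, rescaling produces a quilted plane with two parallel seams, called a *figure eight bubble*.

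These bubbles are close relatives of the affine vortices of the gauged linear sigma model. Both equations are invariant under translations but not under dilations. Many bubbles can therefore form at a single scale, in codimension one, and they have to be counted. Xu [X] glued affine vortices over the half plane at a regular, rigid configuration of codimension one. His theorem underlies the open quantum Kirwan map [WX], and he named the figure eight as a further translation invariant problem to be treated.

For quilts the following is known. Wehrheim and Woodward [WW1] treated strip shrinking when monotonicity excludes bubbles. Bottman and Wehrheim [BW1] proved convergence away from finitely many points, and predicted that figure eights correct the Floer differential in general. Bottman [B1] proved removal of singularities for figure eights, together with width-independent estimates in $L^2$-based Sobolev spaces. An abstract framework for adiabatic limits is developed in [BW2]. Lekili–Lipyanskiy [LL] and Fukaya [F] obtain composition theorems by methods that avoid strip shrinking. We know of no earlier gluing theorem for figure eight bubbles. Such a theorem is also needed, in all codimensions, for the proposed symplectic $(A_\infty,2)$-category, whose domains are Bottman's *witch curves* [B2, AB].

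Our first result is the analogue of Xu's theorem. Its terms are defined in Example 2.4 and Section 3.

**Theorem 1.1.** *Suppose $L_{01}$ and $L_{12}$ have transverse composition with clean self-intersections. Consider a regular and rigid configuration consisting of a quilted strip with a seam in $L_{01}\circ L_{12}$ and any number of figure eight bubbles attached along that seam. Then there is a continuous family of quilted strips $u_\delta$, of widths $\delta\in(0,\delta_0)$, converging to this configuration. Every sequence of quilted strips converging to it eventually belongs to this family, up to translation.*

This is a special case of the main theorem, which is stated precisely in Section 3.

**Theorem 1.2.** *Consider a family of quilted surfaces in which necks may become infinitely long and seams may collide. Assume that colliding seams compose transversely and that the ends are clean. Then the following holds near any nodal holomorphic quilt.*

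1. *The linearized operator is Fredholm.*
2. *If it is surjective, the moduli space is locally the product of the parameter space of the family with a ball in the kernel.*
3. *In general, the moduli space is locally the zero set of a continuous map from such a product to the cokernel.*

*For smooth data with bounded geometry and cleanly immersed compositions, sequences of bounded energy subconverge in this topology to nodal quilts, without loss of energy.*

The proof treats the collision of seams as a regular perturbation. The isoperimetric inequality for a quilted loop does not involve the widths of the patches. By Gehring's lemma it yields a uniform $L^p$ estimate for some $p>2$, as in the theory of elliptic systems with measurable coefficients [Me, Ge, GM]. Transversality then controls the map on a thin patch by the maps on its neighbors. As a result, the positions of the seams and the lengths of the necks can be varied independently, and strip shrinking is one curve in this larger parameter space.

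Several other ideas are borrowed. The extension argument in Lemma 4.3 is that of Shvartsman [S]. The argument in Subsection 5.6 is modelled on collectively compact approximation [An]. Moving nodes by varying the complex structure is done as in [X], and the purely topological form of the gluing theorem follows Pardon [P].

### 1.1. Extensions and applications

Whenever the configurations of Theorem 1.1 are the only limits, the count of quilted strips at small width equals the count of strips with figure eights attached. This is the correction predicted in [BW1]. Theorem 1.2 gives local models over every stratum of the moduli spaces of witch curves (Example 2.5).

The results apply to symplectic reduction. Let $V$ be a closed Hamiltonian $K$-manifold with free quotient $\mu^{-1}(0)/K$. The level set is a Lagrangian correspondence between $V$ and the quotient. It composes transversely with every Lagrangian $L$ in the quotient, giving the brane $L_V$ of [X]. It also composes transversely with every Lagrangian in $V$ that is transverse to $\mu^{-1}(0)$.

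We do not construct orientations, smooth structures or coherent virtual perturbations. In particular, we do not construct the $(A_\infty,2)$-category itself.

## 2. Quilts and Their Moduli

### 2.1. Chains of correspondences

All symplectic manifolds and Lagrangian submanifolds are closed, except in the linear models below. We embed each manifold in a Euclidean space.

A *chain* is a sequence of Lagrangian correspondences $L_k\subset M_{k-1}^-\times M_k$, $k=1,\dots,r$. A *cyclic chain* is defined in the same way with $k\in\mathbb Z/r$. The *fibre product* is
$$Z=\{x=(x_k)\mid (x_{k-1},x_k)\in L_k\text{ for all }k\}.$$
Locally $Z=F^{-1}(0)$, where $F=(F_k)$ and $F_k$ is a submersion cutting out $L_k$. The empty cyclic chain consists of one manifold $M$, and has $Z=M$.

A chain is *composable* if $dF$ is surjective along the fibre product, for the chain and for all its consecutive subchains. Taking symplectic complements, surjectivity is equivalent to the following condition: if $v\in\ker dF$ and $v_0=v_r=0$, then $v=0$. Thus $x\mapsto(x_0,x_r,F(x))$ is an immersion near $Z$. For $x,x'$ near the same point of $Z$ we get
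$$|x-x'|\le C\big(|x_0-x_0'|+|x_r-x_r'|+|F(x)|+|F(x')|\big).\tag{2.1}$$
The immersion $Z\to M_0^-\times M_r$ is the geometric composition.

A cyclic chain is *clean* if $Z$ is a manifold with $TZ=\ker dF$. In that case $\operatorname{dist}(x,Z)\le C|F(x)|$ near $Z$. The *double* of a composable chain is the cyclic chain $L_1,\dots,L_r,L_r^T,\dots,L_1^T$. Its fibre product is $Z\times_{M_0\times M_r}Z$. By (2.1), the diagonal is open and closed in it and consists of clean points. The composition has *clean self-intersections* if the whole double is clean.

The same definitions apply to *linear* chains, made of symplectic vector spaces and Lagrangian subspaces. Linear cyclic chains are always clean.

### 2.2. Domains

Put $S^1=\mathbb R/\mathbb Z$ and fix constants $A\ge1$ and $0<\rho<1$. A *chart* is a box $I\times I'$ or a cylinder $I\times S^1$, with coordinates $(s,t)$. Its seams $\ell_k$ are the graphs of $A$-Lipschitz functions
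$$\theta_1\le\dots\le\theta_r,$$
and its patches are the closed sets $P_k=\{\theta_k(s)\le t\le\theta_{k+1}(s)\}$. Equality of the $\theta_k$ is allowed anywhere.

In a box, the seams avoid the bottom and top sides, and $P_0$ and $P_r$ extend to those sides. On a cylinder we put $\theta_{k+r}=\theta_k+1$ and, if there are seams, require $\theta_{k+1}-\theta_k\le1-\rho$. The patches and seams are labelled by a chain, which is cyclic for a cylinder. We require:
$$\text{if }\theta_b(s)-\theta_a(s)\le\rho\text{ for some }s\text{ and }a\le b,\text{ then }L_a,\dots,L_b\text{ is composable.}\tag{2.2}$$

**Definition 2.1.** A *nodal quilted surface* $\Sigma_0$ is an oriented surface, possibly disconnected, which is compact outside finitely many ends $[0,\infty)\times S^1$. It carries finitely many labelled closed subsets, the patches and seams. These have the form just described on the ends and on finitely many boxes covering the rest. A patch may meet a chart in several disjoint pieces. The cyclic chain of each end is clean. Some ends are grouped in pairs, called *nodes*, whose chains agree after reversing the order.

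A Lagrangian boundary condition is a seam next to a patch labelled by a point.

**Definition 2.2.** A *family* near $\Sigma_0$ is parametrized by a metric space $\mathcal P$ with base point $0$. Each node has a continuous gluing parameter $e^{-2\pi(R+i\tau)}$ on $\mathcal P$ which vanishes at $0$. If $R<\infty$, its two ends are truncated at $s=R$ and identified by $(s,t)\sim(R-s,\tau-t)$, forming a *neck*.

The resulting surface $\Sigma_\lambda$ carries patches and seams with the same labels, in the same charts, and with the same constants $A,\rho$. In each chart of $\Sigma_0$, the functions $\theta_k^\lambda(s)$ are continuous in $(\lambda,s)$.

No relation is imposed between widths and neck lengths. We freely shrink $\mathcal P$ and move the beginning of an end outward, covering the part removed by boxes.

### 2.3. Holomorphic quilts

A *quilted map* $u$ maps each patch to its label and satisfies $(u_{k-1},u_k)(\ell_k)\subset L_k$ in each chart. We require each component to be, locally, the restriction of a $W^{1,q}$ map on an open subset of the surface, for some $q>2$. On a patch of width zero, $u$ records a lift to the fibre product. Seams have measure zero, so $du$ and $u^*\omega$ are defined almost everywhere on the surface.

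Fix a metric on $\Sigma_0$ which is standard on the ends, and a measurable unit vector field $X$ equal to $\partial_s$ on the ends. On a neck we use the field of the nearer end. The equation is
$$\bar\partial u+\nu(z,u)=0,\qquad \bar\partial u:=du(X)+J(z,u)\,du(jX).\tag{2.3}$$
For $\nu=0$ this is the usual Cauchy–Riemann equation. The coefficients may depend on $\lambda$ and on an additional parameter $y$ near $0\in\mathbb R^d$.

**Hypothesis 2.3.** The complex structure $j$ is compatible with the orientation, $J$ is $\omega$-compatible, and $\nu$ vanishes on ends and necks. In each chart the coefficients of every patch are defined for all $z$. They are measurable in $z$ and smooth in $y$ and in the target variable $x$, and they and their $(y,x)$-derivatives are uniformly bounded. If $\lambda_n\to\lambda$, the coefficients and these derivatives converge locally in measure in $z$, uniformly in $(y,x)$.

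A solution with $du\in L^2$ has a limit in $Z$ at each end (Lemma 4.5). It is a *holomorphic quilt* if the two limits agree at each unglued node. Let $\mathcal M$ be the set of triples $(\lambda,y,u)$ with $u$ a holomorphic quilt on $\Sigma_\lambda$.

A sequence converges in $\mathcal M$ if $\lambda_n\to\lambda$, $y_n\to y$, and in each chart
$$u_{n,k}(z_n)\to u_k(z)\quad\text{whenever }z_n\in P_k^{\lambda_n}\text{ and }z_n\to z.$$
On an end which is infinite at $\lambda$ we include $z=\infty$, meaning $s(z_n)\to\infty$ with $s(z_n)\le R_n/2$. Here $R_n=\infty$ for an unpaired end. This is Hausdorff convergence of graphs, so the topology is metrizable.

### 2.4. Examples

**Example 2.4 (strip shrinking).** Let $L_{01},L_{12}$ be as in Theorem 1.1. Let $L_0\subset M_0$ and $L_2\subset M_2$ be Lagrangians such that the cyclic chain $L_0,L_{01},L_{12},L_2$ is clean. Fix compatible almost complex structures.

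A *quilted strip of width* $\delta\ge0$ has these four seams at $t=-1,0,\delta,1+\delta$. We close it up to a cylinder by a patch labelled by a point. A *figure eight* is a finite energy quilt on $\mathbb C$ with seams $L_{01},L_{12}$ at $\operatorname{Im}\zeta=0,1$.

A *simple configuration* consists of a strip of width zero, punctured at distinct points $s_1,\dots,s_m$ of the line $t=0$, and nonconstant figure eights $w_1,\dots,w_m$ whose limits match those at the punctures. If $m=0$ we require the strip to be nonconstant.

Glue the $i$-th plane to the strip by $z=s_i+\delta\zeta$. This gives the strip of width $\delta$. In the coordinates $\zeta=2e^{2\pi(s+it)}$ the seams on the neck are
$$\sin2\pi t=0\qquad\text{and}\qquad\sin2\pi t=\tfrac12e^{-2\pi s}.$$
These are four graphs of bounded slope, so we obtain a family over $\mathcal P=[0,\delta_0)$. To move the punctures, let $y\in\mathbb R^m$ and pull back the complex structure by
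$$\varphi_y(s,t)=\Big(s+\sum_i y_i\chi_i(s),\,t\Big).$$
Here the $\chi_i$ have disjoint compact supports and $\chi_i=1$ near $s_i$.

Quilted strips $u_n$ of widths $\delta_n\to0$ *converge to the configuration* if, after translation, there are $s_{i,n}\to s_i$ with the following properties.

1. The maps $u_{n,0},u_{n,2}$ converge locally uniformly on the open patches, and $u_{n,1}(\cdot,0)$ converges locally uniformly away from the $s_i$, to the components of the given strip.
2. The maps $u_n(s_{i,n}+\delta_n\zeta)$ converge locally uniformly to $w_i$.
3. The energies converge to the total energy of the configuration.

**Example 2.5 (witch curves).** A witch curve is a plane with finitely many parallel lines and marked points on them [B2]. Its stable degenerations are trees of such planes, in which lines may coincide. They are glued by affine maps $z=z_0+\epsilon\zeta$. The lines entering a neck have bounded distance from $\zeta=0$, so they form graphs of bounded slope, as above. Motions of the special points can be absorbed into $j$.

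Hence the curves near any stable witch curve form a family, provided the labels satisfy (2.2) and the ends are clean. The relations among the gluing parameters cause no difficulty, because $\mathcal P$ is arbitrary.

## 3. The Main Theorem

Fix $p\in(2,p_0)$ and $\kappa\in(0,\kappa_0]$, with $p_0,\kappa_0$ as in Section 4. Define a weight $w$ to be $0$ on boxes, $\kappa s$ on ends, and $\kappa\min(s,R-s)$ on necks. Write $\|f\|_{L^p_w}=\|e^wf\|_{L^p}$. For a function on a closed subset $P$ of a chart $\mathcal O$, put
$$\|f\|_W=\inf\big\{\|\tilde f\|_{L^p_w(\mathcal O)}+\|d\tilde f\|_{L^p_w(\mathcal O)}\ :\ \tilde f|_P=f\big\}.\tag{3.1}$$
For data on all patches, or on all seams, we sum over the pieces in all charts. This norm is complete, and it controls the supremum norm with a uniform constant.

Let $(0,0,u)\in\mathcal M$. Let $\mathcal X_u$ be the space of sections of $u^*TM$ over the patches with the following properties.

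- They are tangent to the correspondences along the seams.
- They have finite $W$-norm on boxes.
- On an end with limit $x$, they differ from a constant $v\in T_xZ$ by a section of finite $W$-norm. The two ends of a node have the same $v$.

Linearizing (2.3) gives an operator
$$D_u:\mathbb R^d\oplus\mathcal X_u\to L^p_w.$$
We call $u$ *regular* if $D_u$ is surjective. A simple configuration with $m$ bubbles is *rigid* if $D_u$ has index $m+1$, which is the number of translations of its components.

**Theorem 3.1.** *The operator $D_u$ is Fredholm. Suppose it is surjective, with kernel of dimension $k$. Let $e$ be a smooth $\mathbb R^k$-valued function of $y$ and of the values of the map at finitely many interior points of patches. Assume $e(0,u)=0$ and that $de$ is injective on $\ker D_u$. Then*
$$(\lambda,e):\mathcal M\to\mathcal P\times\mathbb R^k$$
*maps an open neighborhood of $(0,0,u)$ homeomorphically onto an open neighborhood of $(0,0)$.*

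Such a function $e$ exists. Indeed, a section in $\mathcal X_u$ which vanishes on the interiors of the patches vanishes everywhere, by continuity and composability.

**Corollary 3.2.** *For any $(0,0,u)\in\mathcal M$ there are a neighborhood $\mathcal U\subset\mathcal P$ of $0$, a ball $B\subset\ker D_u$ and a continuous map $\sigma:\mathcal U\times B\to\operatorname{coker}D_u$ such that $\sigma^{-1}(0)$ is homeomorphic, over $\mathcal P$, to a neighborhood of $(0,0,u)$.*

*Proof.* Choose continuous, compactly supported sections $f_1,\dots,f_b$ forming a basis of a complement of the image. Move the ends beyond their supports. Add new parameters $y'\in\mathbb R^b$, and add $\sum y_i'\,\Pi_xf_i(z)$ to $\nu$, where $\Pi_x$ is the projection to $T_xM$. Apply Theorem 3.1 to the enlarged equation and let $\sigma$ be the function $y'$. ∎

**Theorem 3.3.** *Suppose that $\nu=0$, that $J$ is independent of $\lambda$ and $z$, and that every chain arising in (2.2) has clean self-intersections. Let $\lambda_n\to0$. Suppose the structures $j_{\lambda_n}$ are standard on ends and necks and converge in $C^\infty$, and that the seams have uniformly bounded second derivatives. Let $u_n$ be holomorphic quilts on $\Sigma_{\lambda_n}$ of bounded energy.*

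*Then, after passing to a subsequence, the surfaces $\Sigma_{\lambda_n}$ form a family near another nodal quilted surface $\Sigma_0'$. In that family the $u_n$ converge to a holomorphic quilt on $\Sigma_0'$, and their energies converge to its energy. The new components of $\Sigma_0'$ are punctured cylinders inserted in ends or necks, and punctured planes with parallel straight seams.*

Theorem 3.1 is proved in Sections 4–6, and Theorem 3.3 in the appendix.

## 4. Preparation

Constants in this section depend on the chains, on $A$ and $\rho$, on the bounds for $j$ and $J$, and on the exponents. They do not otherwise depend on the functions $\theta_k$. We also apply the results to the tangent chains at points of composable or clean fibre products. The constants are uniform in the point, since the relevant linear maps have locally constant rank on a compact set.

Fix small $\epsilon_0,h_0>0$. A quilted map is *small* on a set if each component has oscillation at most $\epsilon_0$ there. By (2.2), the seams meeting a disc of radius at most $h_0$ form a composable chain. By compactness, a map which is small on such a disc takes values near one point of the fibre product of that chain. The same holds on a circle $\{s\}\times S^1$ for the cyclic chain. For linear chains, every map counts as small.

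Compatibility of $J$ gives
$$|du(X)|_J^2+|du(jX)|_J^2=|\bar\partial u|_J^2+2u^*\omega(X,jX).$$
Dividing by $ds\wedge dt(X,jX)$, we obtain a constant $c>0$ with
$$c|du|^2\le C|\bar\partial u|^2+\omega(\partial_su,\partial_tu).\tag{4.1}$$

### 4.1. The isoperimetric inequality

A *loop* for a cyclic chain is a collection of absolutely continuous arcs $\gamma_k:[0,1]\to M_k$ with $(\gamma_{k-1}(1),\gamma_k(0))\in L_k$. Its length $\ell(\gamma)$ is the sum of their lengths.

A quilted map restricts to a loop on almost every circle $\{s\}\times S^1$, with a collapsed patch contributing a constant arc. It also restricts to a loop on the boundary of almost every diamond
$$\Diamond_h=\{2A|s-s_0|+|t-t_0|\le h\}.$$
The sides of the diamond are steeper than the seams. Its left and right halves therefore cross the same seams, once each and in order. So this is a loop for the double of a composable chain. If the map is small, the loop lies near the diagonal, where the double is clean.

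**Lemma 4.1.** *For a small quilted map, these loops have an action $\mathcal A$ satisfying $|\mathcal A(\gamma)|\le C\ell(\gamma)^2$. Moreover,*
$$\int_{\Diamond_h}u^*\omega=\mathcal A(u|_{\partial\Diamond_h}),\qquad \frac{d}{ds}\mathcal A(u(s,\cdot))=\int_{S^1}\omega(\partial_su,\partial_tu)\,dt,$$
*the first for almost every $h$ and the second in the sense of distributions.*

*Proof.* The tuple $(\gamma_k(0))$ satisfies the seam conditions up to $\ell(\gamma)$. By cleanness, the loop lies within $C\ell(\gamma)$ of a point $x\in Z$, which we take nearest to this tuple. Choose local primitives $\alpha_k$ of $\omega_k$ vanishing at $x_k$. Choose functions $H_k$ on $L_k$, vanishing at $x$, with $dH_k=(\alpha_k-\alpha_{k-1})|_{L_k}$. Put
$$\mathcal A(\gamma)=\sum_k\int\gamma_k^*\alpha_k+\sum_kH_k(\gamma_{k-1}(1),\gamma_k(0)).$$
Since $\alpha_k$ vanishes to first order at $x$ and $H_k$ to second order, $|\mathcal A|\le C\ell^2$.

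The first variation of $\mathcal A$ is $\sum_k\int\omega(\delta\gamma_k,\dot\gamma_k)$. Hence $\mathcal A$ vanishes on nearby constant loops, and it does not depend on the choices.

Both formulas follow from the local identity of currents
$$d\Big(\sum_k\mathbf 1_{P_k}u_k^*\alpha_k+\sum_kH_k(u_{k-1},u_k)\,d\mathbf 1_{\{t\ge\theta_k\}}\Big)=u^*\omega.$$
To prove it, extend each component to the whole neighborhood and substitute $\mathbf 1_{P_k}=\mathbf 1_{\{t\ge\theta_k\}}-\mathbf 1_{\{t\ge\theta_{k+1}\}}$. The identity splits into one term without a seam and one term for each seam. The $k$-th term is Stokes' theorem for $(u_{k-1},u_k)$ on a Lipschitz half plane with boundary values in $L_k$. It follows by flattening the seam and $L_k$ and approximating by smooth maps. ∎

### 4.2. Higher integrability

We use Gehring's lemma in the following form [Ge, GM, I]. Write $\langle g\rangle_Q$ for the average over a square $Q$. For each $b$ there is $p_0>2$ with the following property. Let $2\le p<p_0$, and let $g\in L^2(Q_0)$ and $f\in L^p(Q_0)$ be nonnegative. Suppose
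$$\langle g^2\rangle_Q\le b\langle g\rangle_{2Q}^2+\langle f^2\rangle_{2Q}$$
for all squares $Q$ parallel to $Q_0$ with $2Q\subset Q_0$. Then
$$\langle g^p\rangle_{Q_0/2}^{1/p}\le C\langle g^2\rangle_{Q_0}^{1/2}+C\langle f^p\rangle_{Q_0}^{1/p}.$$

In the next two lemmas, $B_h\subset B_{Ch}$ are concentric discs in a chart, $Ch\le h_0$, and $u$ is small on $B_{Ch}$.

**Lemma 4.2.** *There is $p_0>2$ such that, for $2<p<p_0$,*
$$\|du\|_{L^p(B_h)}\le Ch^{2/p-1}\|du\|_{L^2(B_{Ch})}+C\|\bar\partial u\|_{L^p(B_{Ch})}.$$

*Proof.* For any diamond $\Diamond_a$ with $\Diamond_{2a}\subset B_{Ch}$, choose $a'\in(a,2a)$ so that the loop on $\partial\Diamond_{a'}$ has length at most $Ca^{-1}\int_{\Diamond_{2a}}|du|$. By (4.1) and Lemma 4.1,
$$\int_{\Diamond_a}|du|^2\le Ca^{-2}\Big(\int_{\Diamond_{2a}}|du|\Big)^2+C\int_{\Diamond_{2a}}|\bar\partial u|^2.$$
A linear change of coordinates turns the diamonds into squares, and Gehring's lemma applies. ∎

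### 4.3. Thin patches

On a thin patch taken alone, the Sobolev inequality has no uniform constant. The seam conditions restore one.

**Lemma 4.3.** (a) *For $q>2$ and every $k$,*
$$\operatorname{osc}(u_k;P_k\cap B_h)\le Ch^{1-2/q}\|du\|_{L^q(B_{Ch})}.$$

(b) *Each $u_k$ extends from $P_k\cap B_h$ to a map $\tilde u_k$ on $B_h$ with $\|d\tilde u_k\|_{L^p(B_h)}\le C\|du\|_{L^p(B_{Ch})}$.*

*Proof.* (a) Put $m=h^{1-2/q}\|du\|_{L^q(B_{Ch})}$. If a patch contains a vertical segment $\{s\}\times[t_1,t_2]$, then it contains the rhombus
$$\{(s',t'):t_1+A|s'-s|\le t'\le t_2-A|s'-s|\}.$$
All these rhombi are similar. By Morrey's inequality, $u$ has oscillation at most $Cm$ on each nearby rhombus of size $O(h)$, and in particular on its vertical diagonal.

Let $(s,t),(s',t')\in P_k\cap B_h$. Call a patch *thick* if its width at $s$ is at least $8Ah$. If $P_k$ is thick, take a vertical segment of that length in $P_k$ containing $(s,t)$. Its rhombus contains a point over $s'$, which is joined to $(s',t')$ by a vertical segment in $P_k$. So the two values of $u_k$ differ by at most $Cm$.

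Otherwise let $P_a$ and $P_b$ be the nearest thick patches below and above $P_k$. They lie within distance $O(h)$. Put
$$x_a=u_a(s,\theta_{a+1}(s)),\qquad x_i=u_i(s,\theta_i(s))\quad(a<i\le b),$$
and define $x'$ in the same way using $s'$. The intermediate patches have width $O(h)$ at both $s$ and $s'$, so $|F(x)|+|F(x')|\le Cm$. The thick case gives $|x_a-x_a'|+|x_b-x_b'|\le Cm$. By (2.1), $|x-x'|\le Cm$. A further use of the vertical estimate proves (a).

(b) Let $E=P_k\cap\overline{B_h}$ and define
$$g(z)=\sup_{a>0}a^{-1}\operatorname{osc}(u_k;E\cap B_a(z)),\qquad z\in B_h.$$
Choose $q\in(2,p)$. By (a), $g^q$ is bounded by a multiple of the Hardy–Littlewood maximal function of $\mathbf 1_{B_{Ch}}|du|^q$. Hence $\|g\|_{L^p}\le C\|du\|_{L^p(B_{Ch})}$.

Let $\tilde u_k=\sum_Q\phi_Q\,u_k(z_Q)$ on the complement of $E$. Here $(\phi_Q)$ is a Whitney partition of unity and $z_Q\in E$ is a point nearest to $Q$. If $a\ge\frac12\operatorname{dist}(z,E)$, the values of $\tilde u_k$ on $B_a(z)$ are convex combinations of values of $u_k$ on $E\cap B_{Ca}(z)$. For smaller $a$, one has $|d\tilde u_k|\le Cg(z)$ on $B_a(z)$. In both cases
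$$|\tilde u_k(z)-\tilde u_k(z')|\le C|z-z'|\,g(z).$$
The difference quotients of $\tilde u_k$ are thus bounded in $L^p$, which proves (b). ∎

### 4.4. Long cylinders

Write $\mathcal C_i=[i-1,i+1]\times S^1$ and $\mathcal C_i^+=[i-2,i+2]\times S^1$. For data on the patches of a cylinder, write $u[s]=(u_k(s,\theta_k(s)))_k$. If there are no seams, put $u[s]=u(s,0)$.

**Lemma 4.4.** *Let $S\in\mathbb N\cup\{\infty\}$, and let $u$ be small on each $\mathcal C_i^+$, $0\le i\le S$. Put $m_i=\|du\|_{L^p(\mathcal C_i^+)}$. There are points $x^i\in Z$ with $|u[i]-x^i|\le Cm_i$ such that, on $[0,S]\times S^1$ with weight $w=\kappa s$,*
$$\|u-x^S\|_W\le C\|du\|_{L^p_w([-2,S+2]\times S^1)}.$$
*If $S=\infty$ and the right side is finite, the limit $x^\infty=\lim x^i$ exists.*

*Proof.* By Lemma 4.3(a), each component has oscillation at most $Cm_i$ on $\mathcal C_i$. Hence $|F(u[i])|\le Cm_i$, and cleanness gives $x^i$. By Lemma 4.3(b) and a partition of unity, the unweighted norm (3.1) of $u-x^i$ on $\mathcal C_i$ is at most $Cm_i$. Also $|x^i-x^{i+1}|\le C(m_i+m_{i+1})$, so
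$$e^{\kappa i}|x^i-x^S|\le C\sum_{i\le i'\le S}e^{-\kappa(i'-i)}\,e^{\kappa i'}m_{i'}.$$
Young's inequality for sequences finishes the proof. ∎

For solutions of $\bar\partial u=0$, the energy $E(u)=\int u^*\omega$ is comparable to $\|du\|_{L^2}^2$.

**Lemma 4.5.** *There are $\epsilon_1,\kappa_0>0$ such that solutions of $\bar\partial u=0$ have the following properties.*

(a) *If $E(u;B_{Ch})\le\epsilon_1$ and $Ch\le h_0$, then each component has oscillation at most $CE(u;B_{Ch})^{1/2}$ on $B_h$.*

(b) *Let $u$ have finite energy $E$ on $[0,R]\times S^1$, with $R\le\infty$, and energy at most $\epsilon_1$ on every segment of length one. Then, for $3\le i\le R-3$,*
$$\|du\|_{L^p(\mathcal C_i)}\le CE^{1/2}e^{-2\kappa_0\min(i,R-i)}.$$

*In particular, a finite energy solution on an end has a limit $x\in Z$, and $\|u-x\|_W<\infty$.*

*Proof.* (a) Rescale the larger disc to the unit disc and put
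$$o(a)=\sup_{z,k}\operatorname{osc}\big(u_k;P_k\cap B_{a(1-|z|)}(z)\big).$$
By continuity, $o(a)\to0$ as $a\to0$. Two points of a patch at distance $l$ are joined in the patch by a path of length at most $Cl$. So $o(Na)\le C_No(a)$ as long as $Na$ is below a fixed constant.

Lemmas 4.2 and 4.3 give constants $C_0,C_1$ such that $o(C_0a)\le\epsilon_0$ implies $o(a)\le C_1\sqrt E$. The latter bound therefore holds for very small $a$. If it holds for $a$, then
$$o(2C_0a)\le C_{2C_0}C_1\sqrt E\le\epsilon_0$$
for $\epsilon_1$ small, so it holds for $2a$. Iterating up to a fixed scale proves (a).

(b) By (a), after decreasing $\epsilon_1$, the map is small on segments of bounded length away from the boundary. Let $\mathcal E(T)$ be the energy on $[T,R-T]\times S^1$. By Lemma 4.1 it is a difference of two actions, and
$$\mathcal E(T)\le C\int_{\{T,R-T\}\times S^1}|du|^2\,dt\le-C\mathcal E'(T).$$
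If $R=\infty$, the second boundary term is absent, since the action is integrable. Thus $\mathcal E(T)\le CEe^{-4\kappa_0T}$ for some $\kappa_0>0$. Now apply Lemma 4.2. The last assertion follows from Lemma 4.4. ∎

### 4.5. The linear model

Consider a linear cyclic chain on $\mathbb R\times S^1$, with bounded measurable $j$ and $J=J(z)$.

**Proposition 4.6.** *After decreasing $\kappa_0$, the following holds.*

(a) *Every quilted map $\xi$ with $d\xi\in L^2$ satisfies*
$$\|d\xi\|_{L^p(\mathcal C_i)}\le C\sum_{i'}e^{-2\kappa_0|i-i'|}\|\bar\partial\xi\|_{L^p(\mathcal C_{i'})}.$$

(b) *Every compactly supported $f\in L^p$ equals $\bar\partial\xi$ for such a map.*

*Proof.* (a) Multiply (4.1) by $\phi=e^{-4\kappa_0|s-i|}$ and integrate. By Lemma 4.1,
$$\Big|\int\phi\,\xi^*\omega\Big|=\Big|\int\phi'\mathcal A\,ds\Big|\le C\kappa_0\int\phi|d\xi|^2.$$
For small $\kappa_0$ this term is absorbed, giving $\int\phi|d\xi|^2\le C\int\phi|\bar\partial\xi|^2$. Lemma 4.2 then gives (a).

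(b) First suppose the widths are bounded below. In this case the proofs of Lemmas 4.1 and 4.2 also work for maps which are only $W^{1,2}_{\rm loc}$ on each patch, because the seam conditions are linear. Let $\mathcal H$ be the Hilbert space of such maps with $d\xi\in L^2$, modulo constants in $Z$. On $\mathcal H$ one has $\int\xi^*\omega=0$, so
$$\|d\xi\|_{L^2}\le C\|\bar\partial\xi\|_{L^2}.\tag{4.2}$$

Suppose further that $\theta_k=k/r$, that $j$ is standard and that $J$ is constant on each patch. Changing $X$ multiplies $\bar\partial$ by an invertible matrix function, so take $X=\partial_s$. Then $\bar\partial=\partial_s+J\partial_t$. With the Lagrangian seam conditions, $J\partial_t$ is self-adjoint and has compact resolvent. Expansion in its eigenvectors shows that $\bar\partial:\mathcal H\to L^2$ is surjective. The zero modes are solved by integration in $s$.

Bounded measurable structures $(j,J)$ can be joined to these in $L^\infty$, by pointwise geodesics in the spaces of compatible structures. By (4.2) and the continuity method, surjectivity holds for all of them. Any seams with widths bounded below can be straightened by a bi-Lipschitz map, which only changes $j$ and $X$. So surjectivity holds for those seams too. For $f\in L^p$ the solutions are locally $W^{1,p}$, by Lemma 4.2.

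For general seams put $\theta_k^\varepsilon=(1-\varepsilon)\theta_k+\varepsilon k/r$. These have widths bounded below and satisfy (2.2) with $\rho/2$. Extend each component of $f$ by zero and solve on the new patches. By (a), the gradients are uniformly bounded in $L^2\cap L^p$.

After subtracting constants in $Z$, Lemmas 4.3 and 4.4 give extensions bounded in $W^{1,p}_{\rm loc}$. A subsequence converges weakly and locally uniformly. Uniform convergence preserves the seam conditions, and weak convergence preserves the equation on the interiors of the patches. ∎

## 5. The Gluing Construction

Fix $(0,0,u)\in\mathcal M$. We treat the seam conditions as additional equations, so the approximate solution need not satisfy them exactly.

### 5.1. Pregluing

Choose metrics on the targets which are Euclidean near the finitely many limits of $u$. On each end, use Euclidean coordinates centered at the limit, and assume that $u$ stays in these coordinates. Near the origin, the corresponding fibre product is a graph
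$$Z=\{v+q(v):v\in T_0Z\},\qquad q(v)\perp T_0Z,\quad q(0)=0,\quad dq(0)=0.$$
Let $\pi$ denote the orthogonal projection to $T_0Z$.

By Lemmas 4.2–4.5, $u$ has finite $W$-norm in these coordinates. Using a partition of unity and projection to the targets, extend its components to maps $U$ on neighborhoods of the patches. On each end, extend each component to the whole cylinder with finite weighted $W^{1,p}$ norm.

Fix a cutoff function $\gamma$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Define $U_\lambda$ to be $\gamma(s-R/2)U$ on each half of a neck, and $U$ elsewhere. For $\lambda$ near $0$ it is defined on the patches of $\Sigma_\lambda$, and its weighted norm is uniformly bounded.

### 5.2. The weighted spaces

For each node or unpaired end $i$, let $\beta_i$ be a fixed cutoff function supported in its ends or neck. It equals $1$ at distance at least one from the beginning of these ends.

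Let $\mathcal X_\lambda$ be the space of sections of $U_\lambda^*TM$ over the patches, with no seam condition, of the form
$$\eta=\sum_i\beta_iv_i+\xi,\qquad v_i\in T_0Z_i,\qquad\|\eta\|:=\sum_i|v_i|+\|\xi\|_W<\infty.$$
On an infinite end, $v_i$ is the limit of $\eta$. On a neck we make it unique by requiring $v_i=\pi\eta[R/2]$. Put
$$u_\eta=\exp_{U_\lambda}\Big(\eta+\sum_i\beta_iq_i(v_i)\Big).\tag{5.1}$$
Since $\pi q_i=0$, the vectors $v_i$, and then $\eta$, can be recovered from $u_\eta$.

To encode a seam condition, embed the normal bundle of its correspondence $L$ in a trivial bundle. Choose the embedding to have constant fibres near the limits of $u$. The normal coordinate of a tubular neighborhood is then a vector-valued function vanishing exactly on $L$. Evaluate it on $u_\eta$ along the seam, and project to the normal space at the point of $L$ nearest to $U_\lambda$. For $\|\eta\|_\infty$ small, the result vanishes exactly when the seam condition holds. On ends and necks it is $F_k(u_\eta)$, for a fixed defining function $F_k$.

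Let $\mathcal Y_\lambda$ be the direct sum of $L^p_w(U_\lambda^*TM)$ and the space of these normal sections over the seams, with the $W$-norm. Define
$$\mathcal F_\lambda:\mathbb R^d\oplus\mathcal X_\lambda\to\mathcal Y_\lambda\oplus\mathbb R^k$$
for $|y|+\|\eta\|_\infty$ small. Its three components are the left side of (2.3), parallel transported to $U_\lambda$, the seam error just defined, and $e(y,u_\eta)$. Write
$$T_\lambda(y,\eta):=d\mathcal F_\lambda(0)(y,\eta)=\big(D_\lambda\eta+\Phi_\lambda y,\ G_\lambda\eta,\ de(y,\eta)\big).$$

### 5.3. The implicit function theorem

We need three estimates. They are proved in the following subsections.

**Proposition 5.1.** *One has $\|\mathcal F_\lambda(0)\|\to0$ as $\lambda\to0$.*

**Proposition 5.2.** *The second derivatives of $\mathcal F_\lambda$ are uniformly bounded on a ball of fixed radius. Moreover, whenever $|y|+\|\eta\|_\infty$ is below a fixed constant,*
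$$\|\mathcal F_\lambda(y,\eta)-\mathcal F_\lambda(0)-T_\lambda(y,\eta)\|\le C\big(|y|+\|\eta\|_\infty\big)\big(|y|+\|\eta\|\big).\tag{5.2}$$

**Proposition 5.3.** *The operator $D_u$ is Fredholm. Under the assumptions of Theorem 3.1, $T_\lambda$ is invertible for $\lambda$ near $0$, and its inverse is uniformly bounded.*

The contraction mapping principle now gives a radius $a_0>0$, a neighborhood $\mathcal U$ of $0$ in $\mathcal P$, and a ball $B\subset\mathbb R^k$ with the following property. For each $(\lambda,c)\in\mathcal U\times B$, the equation
$$\mathcal F_\lambda(y,\eta)=(0,0,c)\tag{5.3}$$
has exactly one solution of norm at most $a_0$. This solution satisfies
$$|y|+\|\eta\|\le C\big(\|\mathcal F_\lambda(0)\|+|c|\big).\tag{5.4}$$
Define $\mathrm{Glue}(\lambda,c)=(\lambda,y,u_\eta)\in\mathcal M$.

### 5.4. Proof of Proposition 5.1

We prove a linear version at the same time. Given $\eta=\sum\beta_iv_i+\xi\in\mathcal X_0$, extend and cut off $\xi$ as we did $u$, keeping the $v_i$. This gives $\eta^\lambda\in\mathcal X_\lambda$. To compare $L^p$ sections for different $\lambda$, extend them by zero from their patches, and regard each half of a neck as part of an end.

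**Lemma 5.4.** *If $G_0\eta=0$, then $\|G_\lambda\eta^\lambda\|_W\to0$, and $D_\lambda\eta^\lambda+\Phi_\lambda y\to D_0\eta+\Phi_0y$ in $L^p_w$.*

*Proof of Proposition 5.1 and Lemma 5.4.* The cutoffs change $U$ and $\xi$ by amounts tending to zero in the weighted $W^{1,p}$ norm. The indicator functions of the patches converge almost everywhere, and the coefficients converge boundedly in measure. Dominated convergence gives both assertions about the first component.

For the seam component, use the fixed extensions to define the seam error, or its linearization, on a neighborhood of the original seam $\ell^0$. On an end it is defined on the whole cylinder. This gives a function $g$ of finite weighted $W^{1,p}$ norm which vanishes on $\ell^0$. In the linear case, finiteness uses $dF(0)v_i=0$.

Replace each scalar component of $g$ by $\operatorname{sign}(g)(|g|-\varepsilon)_+$. As $\varepsilon\to0$, these functions converge to $g$ in norm. Each vanishes near $\ell^0$ and outside a compact set, and hence vanishes on $\ell^\lambda$ for $\lambda$ near $0$. By (3.1), the norm of $g|_{\ell^\lambda}$ tends to zero.

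Finally, $e(0,U_\lambda)=0$ for $\lambda$ near $0$. ∎

### 5.5. Proof of Proposition 5.2

It suffices to estimate extensions in each chart and take the infimum. Composing an extension of $\xi$ with the retraction onto a ball, we may assume that its supremum norm is that of $\xi$ on the patch. This does not increase its weighted norm. Note also that $|v_i|+\|\xi\|_\infty\le C\|\eta\|_\infty$.

The first component of $\mathcal F_\lambda$ is affine in $(dU_\lambda,d\eta)$. Its coefficients are smooth in $(y,U_\lambda,\eta,v_i)$, and its remaining terms are supported in a fixed compact set $K$. Its Taylor remainder is therefore bounded pointwise by
$$C\mu\big(|d\eta|+\mu|dU_\lambda|+\mu\mathbf 1_K\big),\qquad\mu=|y|+\|\eta\|_\infty.$$
This gives (5.2) for that component.

For the seam component on boxes, apply the product rule to the Taylor remainder. On the part of an end or neck where $\beta_i=1$, this component is
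$$F_k(v+q(v)+U_\lambda+\xi).$$
It vanishes when $U_\lambda+\xi=0$. Its Taylor remainder in $(v,\xi)$ is thus a sum of multilinear terms of the types $(v,v,U_\lambda)$, $(v,\xi)$ and $(\xi,\xi)$, with smooth bounded coefficients. Their $W$-norms are at most $C\|\eta\|_\infty\|\eta\|$.

The component $e$ is a smooth function of finitely many values. This proves (5.2). Differentiating the same expressions twice, and using $\|\eta\|_\infty\le C\|\eta\|$, gives the bound on the second derivatives. ∎

### 5.6. Proof of Proposition 5.3

**Step 1. The model operators.** Take a linear cyclic chain and $U=0$. Consider either one cylinder with weight $\kappa|s|$, or two cylinders joined at a node with neck length $R\le\infty$. For finite $R$, the second surface is a cylinder with weight $\kappa\operatorname{dist}(s,\{0,R\})$. Define $\mathcal X,\mathcal Y$ as above. We claim that
$$\mathcal X\to\mathcal Y\oplus Z,\qquad\eta\mapsto(\bar\partial\eta,\,G\eta,\,\pi\eta[0])\tag{5.5}$$
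is an isomorphism with uniformly bounded inverse.

First, any seam data $g$ equal $G\eta'$ for some $\eta'$ with $\|\eta'\|\le C\|g\|_W$. To see this, extend $g$ and use a partition of unity by small discs. The seams meeting one disc are composable, so the linear map $F$ for those seams has a right inverse. Apply it pointwise and sum. This bounds $\|\eta'\|_W$. On a neck, $|\eta'[R/2]|\le Ce^{-\kappa R/2}\|\eta'\|_W$, so it also bounds $\|\eta'\|$.

We may therefore restrict to $G\eta=0$. Since $|w'|\le\kappa_0$, Proposition 4.6(a) and Young's inequality give
$$\|d\eta\|_{L^p_w}\le C\|\bar\partial\eta\|_{L^p_w}.$$
Apply Lemma 4.4 on each interval on which $w$ is monotone. This bounds $\|\eta\|$ by $C(\|\bar\partial\eta\|_{L^p_w}+|\pi\eta[0]|)$.

The same estimates show that the solutions in Proposition 4.6(b) belong to $\mathcal X$. So the image is closed and dense. If $R=\infty$, solve on the two cylinders separately and add a constant to one solution to match the limits. The claim follows.

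**Step 2. Localization.** In target coordinates,
$$D_\lambda\eta=d\eta(X)+J(z,U_\lambda)d\eta(jX)+b(z,U_\lambda)(\eta,dU_\lambda)+c(z,U_\lambda)\eta,\qquad G_\lambda\eta=g(U_\lambda)\eta.$$
The coefficients are bounded, $g$ is smooth, and $c=0$ on ends and necks.

Let $z_0\in\Sigma_0$, and let $x$ be the tuple of values of $u$ at $z_0$. Place a neighborhood of $z_0$ in a cylinder. Continue the seams passing through $z_0$, for each $\lambda$ near $0$, by constant functions. Add the transposed chain on the opposite side of the cylinder. Label everything by the tangent chain at $x$, and extend the coefficients boundedly.

Let $\chi_h$ be a cutoff function at scale $h$ around $z_0$. Morrey's inequality gives
$$\|\chi_h(U-x)\|_{W^{1,p}}\le C\|dU\|_{L^p(B_{2h})}\to0\qquad(h\to0).$$
Replace $U_\lambda$ in the coefficients by $x+\chi_h(U-x)$, and replace $c$ by $\chi_hc$. For small $h$, the resulting operator on the cylinder is as close in norm as we wish to the model operator, uniformly in $\lambda$. So (5.5) remains uniformly invertible for it. Near $z_0$ it equals $(D_\lambda,G_\lambda)$.

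On an end or neck, use the tangent chain at the limit and cut off $U_\lambda$ at distance $S$ from the beginning of the ends. With the weight shifted by $\kappa S$, the norm of the remaining part tends to zero as $S\to\infty$, uniformly in $\lambda$. The same conclusion follows for a fixed large $S$. On the constant part $v$ of a section, we use $g(U_\lambda)v=(g(U_\lambda)-g(0))v$.

**Step 3. Global estimates.** Choose a finite cover by the sets of Step 2. Take a subordinate partition of unity $\chi_\alpha$ and cutoffs $\chi'_\alpha$ equal to $1$ on $\operatorname{supp}\chi_\alpha$. Their derivatives are supported in a fixed compact set $K\subset\Sigma_0$. The operator $G_\lambda$ commutes with these functions, and their commutators with $D_\lambda$ have order zero.

Applying the local estimates to $\chi_\alpha\eta$, and enlarging $K$ if necessary, gives
$$\|\eta\|\le C\big(\|D_\lambda\eta\|_{L^p_w}+\|G_\lambda\eta\|_W+\|\eta\|_{C^0(K)}\big).\tag{5.6}$$
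Given $f\in\mathcal Y_\lambda$, solve the local equations with data $\chi_\alpha f$. We obtain $\eta_\alpha$ with $\|\eta_\alpha\|\le C\|f\|$, and
$$(D_\lambda,G_\lambda)\sum_\alpha\chi'_\alpha\eta_\alpha=f+\Big(\sum_\alpha[D_\lambda,\chi'_\alpha]\eta_\alpha,\ 0\Big).\tag{5.7}$$

The embedding $W^{1,p}\subset C^0$ is compact over $K$. So (5.6) shows that $(D_0,G_0)$ has closed image and finite-dimensional kernel. By (5.7), the unit ball of its cokernel is precompact, and $G_0$ is surjective. Since $\mathcal X_u=\ker G_0$, it follows that $D_u$ is Fredholm. Under the assumptions of Theorem 3.1, it also follows that $T_0$ is invertible.

**Step 4. Uniform injectivity.** Suppose $\lambda_n\to0$, $|y_n|+\|\eta_n\|=1$ and $T_{\lambda_n}(y_n,\eta_n)\to0$. Pass to a subsequence so that $y_n$ and the $v_{i,n}$ converge, and extensions of $\xi_n$ converge weakly and locally uniformly. By lower semicontinuity, the limit $(y,\eta)$ belongs to $\mathbb R^d\oplus\mathcal X_0$.

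The equation passes to the limit on the interiors of the patches, because the coefficients converge boundedly in measure. The seam conditions and point evaluations pass to the limit by uniform convergence. Hence $T_0(y,\eta)=0$, and $(y,\eta)=0$. Then $\eta_n\to0$ uniformly on its patches over $K$, contradicting (5.6).

**Step 5. Surjectivity.** Suppose $T_{\lambda_n}$ is not surjective for some $\lambda_n\to0$. Its image is closed, so there is a unit vector $f_n$ at distance at least $1/2$ from it.

By (5.7), $f_n$ is congruent modulo the image to $(k_n,0,c_n)$. Here $c_n$ is bounded and
$$k_n=-\sum_\alpha[D_{\lambda_n},\chi'_\alpha]\eta_{\alpha,n}.$$
The extensions of $\eta_{\alpha,n}$ are bounded in $W^{1,p}$ over $K$. After passing to a subsequence they converge uniformly. Therefore $k_n\to k$ in $L^p_w$, and we may assume $c_n\to c$.

Solve $T_0(y,\eta)=(k,0,c)$. By Lemma 5.4,
$$\|T_{\lambda_n}(y,\eta^{\lambda_n})-(k_n,0,c_n)\|\to0.$$
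This contradicts the choice of $f_n$, and proves Proposition 5.3. ∎

## 6. Surjectivity of the Gluing Map

### 6.1. Proof of Theorem 3.1

For small $\varepsilon>0$, consider the open set
$$\mathcal S=\big\{(\lambda,y,u')\in\mathcal M:\ (\lambda,e(y,u'))\in\mathcal U\times B,\ \ |y|+\sup\operatorname{dist}(u',U_\lambda)<\varepsilon\big\}.$$
Let $(\lambda,y,u')\in\mathcal S$. By Lemmas 4.2 and 4.3, the components of $u'$ are locally restrictions of $W^{1,p}$ maps. By Lemma 4.5, they have the required decay on every infinite end. Inverting (5.1) therefore gives $u'=u_\eta$ with
$$\|\eta\|<\infty,\qquad\|\eta\|_\infty\le C\varepsilon.$$
Proposition 5.3 and (5.2) yield
$$|y|+\|\eta\|\le C\big(\|\mathcal F_\lambda(0)\|+|e(y,u')|\big)+C\varepsilon\big(|y|+\|\eta\|\big).$$
Fix $\varepsilon$ so that the last term can be absorbed. After shrinking $\mathcal U$ and $B$, we get $|y|+\|\eta\|\le a_0$. By uniqueness in (5.3), every point of $\mathcal S$ is in the image of $\mathrm{Glue}$.

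By (5.4), a further shrinking makes every glued solution satisfy the inequality defining $\mathcal S$ with $\varepsilon/2$. Thus $(\lambda,e):\mathcal S\to\mathcal U\times B$ is a continuous bijection with inverse $\mathrm{Glue}$.

It remains to prove that the inverse is continuous. Let $(\lambda_n,c_n)\to(\lambda,c)$. The corresponding $(y_n,\eta_n)$ are bounded in norm. Any subsequence therefore has a further subsequence for which $y_n$ and the $v_{i,n}$ converge, and the extensions converge weakly and locally uniformly.

On the ends which are infinite at $\lambda$, the bound $|\xi_n|\le Ce^{-w}$ gives convergence at infinity, and hence the matching conditions. The limit is a holomorphic quilt, and the convergence takes place in $\mathcal M$. The limit has $e=c$ and belongs to $\mathcal S$, so it equals $\mathrm{Glue}(\lambda,c)$. ∎

### 6.2. Proof of Theorem 1.1

Apply Theorem 3.1 to the family of Example 2.4. For each small $\delta>0$, the fibre $\mathcal S_\delta$ is an open ball of dimension $m+1$. A point $(y,u')$ in it determines a quilted strip $\hat u=u'\circ\varphi_y^{-1}$ of width $\delta$, which is nonconstant.

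For $(a,y')$ near $(0,y)$ in $\mathbb R\times\mathbb R^m$, the map
$$(a,y')\mapsto\big(y',\ \hat u(\cdot+a,\cdot)\circ\varphi_{y'}\big)$$
is continuous and takes values in $\mathcal S_\delta$. It is injective, because a nonconstant strip of finite energy has no translation symmetry. By invariance of domain, its image is open. The translation class of $\hat u$ is therefore locally constant on $\mathcal S_\delta$, and hence constant.

Let $u_\delta$ be the strip determined by $\mathrm{Glue}(\delta,0)$. This family is continuous. By (5.4) and Proposition 5.1, it converges to the given configuration.

Conversely, suppose $u_n$ converges to the configuration, and put $y_{i,n}=s_{i,n}-s_i$. Convergence on the open patches accounts for all of the limiting energy. So there are no bad points or bad necks in the sense of the appendix. By Lemma A.1, the triples $(\delta_n,y_n,u_n\circ\varphi_{y_n})$ converge in $\mathcal M$ to the configuration. They eventually lie in $\mathcal S$, so $u_n$ is a translate of $u_{\delta_n}$. ∎

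## Appendix A. Compactness

Let $u_n$ be as in Theorem 3.3. Pass to a subsequence whose energy measures converge weakly on compact subsets of $\Sigma_0$.

A *bad point* is an atom of the limiting measure of mass at least $\epsilon_1$. There are finitely many. An end or neck is *bad* if, along a subsequence, it contains segments $[s_n,s_n+1]\times S^1$ of energy at least $\epsilon_1$, with $s_n\to\infty$ and $R_n-s_n\to\infty$.

**Lemma A.1.** *A subsequence converges locally uniformly away from the bad points to a solution, and the energy measures converge there to its energy measure. If there are no bad points, ends or necks, it converges in $\mathcal M$, and the total energies converge.*

*Proof.* Near a point which is not bad, Lemmas 4.5(a), 4.2 and 4.3 give extensions bounded in $W^{1,p}$. A subsequence converges weakly and uniformly, and its limit is a solution. On the interiors of the patches the convergence is smooth, by ordinary elliptic regularity. The $L^p$ bound makes the energy densities uniformly integrable, so no energy is lost along the seams.

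If an end or neck is not bad, there is $S$ such that Lemma 4.5(b) applies on $[S,R_n-S]\times S^1$ for all large $n$. By that lemma and Lemma 4.3(a), the energy and the oscillations of all components on $[S',R_n-S']\times S^1$ tend to zero as $S'\to\infty$, uniformly in $n$. This gives the matching conditions and the remaining assertions. ∎

*Proof of Theorem 3.3.* Let $\mathcal E$ be the energy of the limit in Lemma A.1. We modify the limiting surface, passing to subsequences, until nothing is bad.

Suppose $z$ is a bad point. Choose holomorphic coordinates for the $j_{\lambda_n}$ near $z$ which converge smoothly. Among discs centered in a small fixed neighborhood of $z$, choose one of least radius $r_n$ carrying energy $\epsilon_1/2$. Denote its center by $z_n$. Then $r_n\to0$, and $z_n\to z$ by Lemma A.1.

Let $d_{n,k}$ be the distances from $z_n$ to the seams whose limits pass through $z$. Arrange that all ratios among these numbers and $r_n$ converge in $[0,\infty]$. Insert a plane at scale $r_n$. Also insert a punctured plane for each class of mutually comparable scales $d_{n,k}\gg r_n$. These components, ordered by scale, form a chain attached at $z$.

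The seams near $z$ are ordered and have bounded second derivatives, so they have a common limiting tangent. Their rescalings therefore converge to parallel lines. On an annulus between consecutive scales, each seam is either absent or consists of two graphs in logarithmic polar coordinates. These graphs have bounded first and second derivatives, and lie near two opposite directions. Thus (2.2) holds on the new necks. Their cyclic chains are empty or are doubles of composable chains, so they are clean by assumption.

Identify the coordinates centered at $z_n$ with the limiting coordinate by diffeomorphisms converging to the identity. We obtain a family satisfying the hypotheses of the theorem. By minimality of $r_n$, the innermost plane has no bad point. Its limiting map has energy at least $\epsilon_1/2$, so $\mathcal E$ has increased by at least this amount.

Suppose instead that there is no bad point, but an end or neck is bad. Insert a cylinder centered at $s_n$. The translated seams subconverge by the Arzelà–Ascoli theorem, and the cyclic chain is unchanged. If the new cylinder has a bad point, apply the preceding modification. Otherwise its limiting map has energy at least $\epsilon_1$.

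Since $\mathcal E\le\sup_nE(u_n)$, the process stops after finitely many steps. Lemma A.1 then completes the proof. ∎
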